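\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Augmentation ideals and the structure of $I^{\otimes d}\otimes F$\\ in the category $\mathcal{F}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}

\newtheorem{thm-intro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{conv}[theo]{Convention}

\begin{document}

\maketitle

\begin{abstract}
Djament showed in 2006 that the functor $I^{\otimes 2}\otimes\Lambda^n$ between $\FF$-vector spaces is artinian of type $2$. We give a short and direct proof. It shows without change that $I^{\otimes d}\otimes F$ is artinian of type $d$ for every $d$, every finite functor $F$ and every finite ground field.

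The proof regards the standard projective functors as group algebras. It reduces the theorem to a statement on products of augmentation ideals, which follows from Shapiro's lemma.

\begin{center}{\bf R\'esum\'e}\end{center}

Djament a \'etabli en 2006 que le foncteur $I^{\otimes 2}\otimes\Lambda^n$ entre $\FF$-espaces vectoriels est artinien de type $2$. Nous en donnons une preuve courte et directe. Elle montre sans changement que $I^{\otimes d}\otimes F$ est artinien de type $d$ pour tout $d$, tout foncteur fini $F$ et tout corps de base fini.

Cette preuve voit les projectifs standard comme des alg\`ebres de groupes. Elle ram\`ene le th\'eor\`eme \`a un \'enonc\'e sur les produits d'id\'eaux d'augmentation, qui d\'ecoule du lemme de Shapiro.
\end{abstract}

\smallskip

\noindent
\begin{small}{\em Keywords:} functor categories, artinian conjecture, augmentation ideals, Krull filtration.

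\noindent
{\em Math. classification:} 16P60, 18A25, 20C33, 20J06.
\end{small}

\section*{Introduction}

Let $k$ be a finite field and let $\F$ be the category of functors from finite-dimensional $k$-vector spaces to $k$-vector spaces. Its injective objects came to attention through the work of Henn, Lannes and Schwartz on unstable modules over the Steenrod algebra \cite{HLS}. The basic ones are the tensor powers of the functor $I:V\mapsto k^{V^*}$. The {\em artinian conjecture} of Lannes and Schwartz asserts that $I^{\otimes d}$ is artinian. Its strong form asserts that $I^{\otimes d}$ is artinian {\em of type $d$}, a bound of Krull dimension type which is recalled in \S\,\ref{s-type}.

Over $\FF$, Piriou treated $I\otimes\Lambda^n$ \cite{Pir}, and Powell treated $I^{\otimes 2}$ \cite{Po-2} and $I\otimes F$ for $F$ of finite length \cite{Po-F}. Building on these results, Djament obtained the following theorem \cite[Th\'eor\`eme 1 and \S\,5.3]{Dj-div}, which we prove anew.

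\begin{thm-intro}\label{th1}
Let $k=\FF$. For every $n\geq 0$, the functor $I^{\otimes 2}\otimes\Lambda^n$ is artinian of type $2$. In particular it is artinian.
\end{thm-intro}

The original proof tracks composition factors through the functor of division by $\Lambda^1$, using the modular representation theory of the symmetric groups. Djament later reached $I^{\otimes 2}\otimes F$ and $I^{\otimes 3}\otimes F$ over $\FF$ by means of Grassmannian functor categories and of Powell's functors $\tilde\nabla_n$ \cite{Dj-gr,Dj-3}. The artinian conjecture itself was proved by Putman and Sam \cite{PS} and by Sam and Snowden \cite{SS}; the shortest accounts we know are \cite{Dj-B,Kr}. That argument passes to a combinatorial source category, orders the monomials of its projectives, and concludes with a well-quasi-ordering theorem of Higman type. It gives the chain condition but not the type. The sharper conjecture on the Krull dimension \cite[Conjecture 6.8]{K-surv} is listed as open in \cite[\S\,1.2.2]{Ga}.

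The proof below gives the chain condition and the type in a single induction. It uses no monomial order, no well-quasi-ordering, no auxiliary category, no description of the simple functors and no previously known case. Apart from the first properties of polynomial functors, it needs only Shapiro's lemma and the cohomology ring of an elementary abelian group. Nothing in it is special to $d=2$ or to $\FF$, so we prove the following statement.

\begin{thm-intro}\label{th2}
Let $k$ be a finite field, $d\geq 0$ an integer and $F$ a functor of finite length in $\F$. Then $I^{\otimes d}\otimes F$ is artinian of type $d$.
\end{thm-intro}

We work with the dual functors $P_E=k[\hom(E,-)]$, whose values are commutative group algebras. A subspace $W\subset E$ defines an ideal $\fa_W$ of $P_E$, the kernel of the restriction $P_E\to P_W$. There are two steps.
\begin{enumerate}
\item If all the $W_i$ have dimension $<d$, then $P_E/\fa_{W_1}\cdots\fa_{W_m}$ is built, by subquotients and extensions, from functors $P_W\otimes F'$ with $\dim W<d$ and $F'$ of finite length (Proposition \ref{p-prod}).
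\item The functor $P_{k^d}\otimes F$ has a finite filtration in which each proper quotient of each layer is a quotient of such a functor $P_E/\fa_{W_1}\cdots\fa_{W_m}$ (Lemma \ref{l-length} and Proposition \ref{p-det}).
\end{enumerate}

Section \ref{s1} fixes the definitions. Sections \ref{s2} and \ref{s3} carry out the two steps, and the theorems follow in \S\,\ref{s-main}. The rest of Section \ref{s4} is not needed for them. It shows that the type $d$ cannot be lowered, and it recovers the finer result of \cite{Dj-div} on the functors $L^2_n$ and $D^2_n$.

Several ideas come from earlier work. The grading by subspaces in Section \ref{s3} underlies Djament's Grassmannian functor categories, and Lemma \ref{l-length} is a form of his finiteness criterion in those categories \cite[\S\,5.5]{Dj-gr}. The closest results to Proposition \ref{p-det} are Powell's simplicity theorem \cite{Po-inj} and its generalisation by Djament \cite[\S\,16.2]{Dj-gr}. Their conclusion is that the proper quotients are $\tilde\nabla_d$-nilpotent, and the remaining obstacle was to describe such functors. Step 1 replaces that description. Finally, the dual of $P_E/\fa_{W_1}\cdots\fa_{W_m}$ consists of the solutions of a system of partial difference equations. Austin \cite{Au} studied such systems on compact abelian groups by means of group cohomology, and the device of removing the terms of a sum by differencing also appears there. No result of these papers is used in our proofs.

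\paragraph*{Notation and conventions}
\begin{itemize}
\item The field $k$ is finite, of characteristic $p$. The letters $E,U,V,W,Z$ denote finite-dimensional $k$-vector spaces. Unmarked tensor products are over $k$.
\item The vector space with basis a set $S$ is written $k[S]$, and its basis vectors are written $[s]$.
\item A full subcategory of $\F$ is {\em thick} if it contains $0$ and is stable under subobjects, quotients and extensions.
\item The {\em layers} of a filtration are its successive quotients. A {\em proper quotient} is a quotient by a nonzero subfunctor.
\end{itemize}

\tableofcontents

\section{Preliminaries}\label{s1}

\subsection{Projective functors and their ideals}

Put $P_E(V)=k[\hom(E,V)]$ and $P=P_k$, so that $P_E\simeq P^{\otimes\dim E}$. The duality $DX(V)=X(V^*)^*$ is an exact anti-equivalence on functors with finite-dimensional values. It commutes with their tensor products, and $I=DP$.

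For $X$ in $\F$, $x\in X(E)$ and $\theta=\sum c_\varphi[\varphi]\in P_E(V)$, we write
$$\theta_*x=\sum c_\varphi\,X(\varphi)(x)\in X(V).$$
Then $\theta\mapsto\theta_*x$ is a morphism $P_E\to X$ whose image is the subfunctor generated by $x$.

We regard $P_E(V)$ as the algebra of the {\em additive} group $\hom(E,V)$. Thus $[\varphi][\psi]=[\varphi+\psi]$ and $1=[0]$, and $P_E$ is a functor to commutative algebras. An {\em ideal} of $P_E$ is a subfunctor whose values are ideals. Sums and products of ideals are ideals.

\begin{nota}
For a subspace $W\subset E$, let $\fa_W\subset P_E$ be the ideal generated by the elements $[\psi]-1$ with $\psi|_W=0$.
\end{nota}

A linear map vanishing on $W\cap W'$ is the sum of a map vanishing on $W$ and a map vanishing on $W'$. Hence
\begin{equation}\label{e-sum}
\fa_{W\cap W'}=\fa_W+\fa_{W'}.
\end{equation}

\subsection{Finite functors}

A functor $F$ is {\em polynomial of degree $\leq n$} if the $(n+1)$-st differences of the maps $\varphi\mapsto F(\varphi)$ vanish. In our notation,
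\begin{equation}\label{e-pol}
\theta_*u=0\qquad\text{for all }u\in F(E)\text{ and }\theta\in\fa_0^{n+1}(V)\subset P_E(V).
\end{equation}
We call $F$ {\em finite} if it is polynomial with finite-dimensional values. This is equivalent to having finite length, and it implies that $\dim F(k^r)$ is a polynomial function of $r$ \cite{K1}. Additive functors with finite-dimensional values are finite. Finite functors are stable under subquotients, finite sums, tensor products and duality. For instance, $\Lambda^n$ is finite.

\begin{lm}\label{l-hom}
For every $Z$ and every $j\geq0$, the group homology functor $V\mapsto H_j(\hom(Z,V);k)$ is finite.
\end{lm}

\begin{proof}
For a finite elementary abelian $p$-group $A$, the algebra $H^*(A;k)$ is generated by the classes in $H^1(A;\mathbb{F}_p)=\hom(A,\mathbb{F}_p)$ and their Bocksteins \cite[\S\,3.5]{Be}. Dually, $H_j(A;k)$ embeds naturally in a finite sum of tensor powers of the additive functor $k\otimes_{\mathbb Z}A$.
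\end{proof}

\subsection{Functors of type $d$}\label{s-type}

\begin{defi}\label{d-type}
Let $\N_{-1}=\{0\}$. For $d\geq0$, let $\N_d$ be the class of functors having a finite filtration whose layers $Y$ satisfy
\begin{equation}\tag{$*_d$}
\text{every proper quotient of $Y$ lies in $\N_{d-1}$.}
\end{equation}
The objects of $\N_d$ are called {\em noetherian of type $d$}. A functor that satisfies $(*_d)$ and is not in $\N_{d-1}$ is {\em simple noetherian of type $d$}. The dual notions are {\em artinian} and {\em simple artinian of type $d$}.
\end{defi}

\begin{lm}\label{l-type}
The class $\N_d$ is thick and consists of noetherian functors. For $d\geq 0$ it contains $\N_{d-1}$.
\end{lm}

\begin{proof}
We use induction on $d$. Since $\N_{d-1}$ is thick, its objects satisfy $(*_d)$, and $(*_d)$ passes to subfunctors and quotients. So $\N_d$ is thick and contains $\N_{d-1}$. If $Y$ satisfies $(*_d)$, an increasing chain in $Y$ with a nonzero term $M$ is stationary, because $Y/M$ is noetherian. Extensions of noetherian functors are noetherian.
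\end{proof}

Refining the layers that lie in $\N_{d-1}$, one sees that $\N_d$ consists of the functors with a finite filtration by simple noetherian functors of types $\leq d$. So Definition \ref{d-type} agrees with the one used in \cite[\S\,5.1]{Dj-div}.

\begin{nota}
Let $\C_d$ be the smallest thick subcategory of $\F$ containing $P_W\otimes F$ whenever $\dim W\leq d$ and $F$ is finite. In particular $\C_{-1}=\{0\}$.
\end{nota}

Our aim is to show that $\C_d\subset\N_d$.

\section{Products of augmentation ideals}\label{s2}

\begin{conv}
In this section, $W_1,\dots,W_m$ are subspaces of $E$ of dimension $\leq d$. Repetitions are allowed.
\end{conv}

For a space $V$, consider the groups
$$G_i=\hom(E/W_i,V)\subset\hom(E,V),\qquad G=G_1\times\dots\times G_m .$$
The sum map $G\to\hom(E,V)$ makes $P_E(V)$ an algebra over $k[G]=k[G_1]\otimes\dots\otimes k[G_m]$. The augmentation ideal $J_i$ of $k[G_i]$ generates the ideal $\fa_{W_i}(V)$, and it fits into the exact sequence
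\begin{equation}\label{e-aug}
0\to J_i\to k[G_i]\to k\to0 .
\end{equation}
Choose for each $i$ one of the three terms $L_i$ of this sequence, and put
$$L=L_1\otimes\dots\otimes L_m,\qquad \T_j(L)(V)=\operatorname{Tor}_j^{k[G]}\big(P_E(V),L\big).$$
The groups, the modules and the sequence (\ref{e-aug}) are all functorial in $V$. Hence the $\T_j(L)$ are objects of $\F$, and the long exact sequences relating them are exact sequences in $\F$.

\begin{lm}\label{l-tor}
If $L_i=k$ for at least one index $i$, then $\T_j(L)\in\C_d$ for all $j\geq0$.
\end{lm}

\begin{proof}
We use induction on the number of indices $i$ with $L_i=J_i$.

Suppose there is none. The set $S=\{i\mid L_i=k\}$ is nonempty, and $L$ is induced from the trivial module of $G_S=\prod_{i\in S}G_i$. By Shapiro's lemma,
$$\T_j(L)(V)\simeq H_j\big(G_S;P_E(V)\big).$$
The diagonal map $E\to\bigoplus_{i\in S}E/W_i$ has kernel $W=\bigcap_{i\in S}W_i$, of dimension $\leq d$. Choose a complement $E'$ of its kernel and a complement $Z$ of its image. These choices do not involve $V$, and they give natural isomorphisms
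$$G_S\simeq\hom(E',V)\times\hom(Z,V),\qquad P_E(V)\simeq k[\hom(E',V)]\otimes P_W(V).$$
The group $\hom(E',V)$ acts by translation on the first tensor factor, and $\hom(Z,V)$ acts trivially. Thus $P_E(V)$ is induced from the trivial $\hom(Z,V)$-module $P_W(V)$. Shapiro's lemma now gives
$$\T_j(L)\simeq P_W\otimes H_j(\hom(Z,-);k),$$
which lies in $\C_d$ by Lemma \ref{l-hom}.

Suppose next that $L_i=J_i$ for some $i$. Replace this factor by $k[G_i]$ to obtain $L'$, and by $k$ to obtain $L''$. The induction hypothesis applies to both. From (\ref{e-aug}) we get an exact sequence
$$\T_{j+1}(L'')\to\T_j(L)\to\T_j(L'),$$
so $\T_j(L)\in\C_d$.
\end{proof}

\begin{pr}\label{p-prod}
The functor $P_E/\fa_{W_1}\cdots\fa_{W_m}$ lies in $\C_d$.
\end{pr}

\begin{proof}
We use induction on $m$. For $m=0$ the product is $P_E$ and the quotient is zero. For $m\geq1$, put $\fb=\fa_{W_1}\cdots\fa_{W_{m-1}}$ and $J=J_1\otimes\dots\otimes J_{m-1}$. Multiplication defines a morphism $\T_0(J\otimes k[G_m])\to P_E$ with image $\fb$. Its composite with the first arrow of the exact sequence
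$$\T_0(J\otimes J_m)\to\T_0(J\otimes k[G_m])\to\T_0(J\otimes k)\to0$$
has image $\fb\,\fa_{W_m}$. So $\fb/\fb\,\fa_{W_m}$ is a quotient of $\T_0(J\otimes k)$, and it lies in $\C_d$ by Lemma \ref{l-tor}. Since $P_E/\fb\in\C_d$ by induction, the result follows.
\end{proof}

\section{Detection of homogeneous components}\label{s3}

\begin{conv}
In this section, $X=P_U\otimes F$, where $\dim U\leq d$ and $F$ is finite of degree $\leq n$.
\end{conv}

\subsection{Graded subfunctors}

For a subspace $W\subset V$, let $X(V)_W$ be the span of the elements $[\alpha]\otimes u$, where $\alpha:U\to V$ has image $W$ and $u\in F(V)$. It is zero if $\dim W>d$. We have
$$X(V)=\bigoplus_{W\subset V}X(V)_W,\qquad X(\varphi)\big(X(V)_W\big)\subset X(V')_{\varphi(W)}\quad\text{for }\varphi:V\to V'.$$
The elements of the summands $X(V)_W$ are called {\em homogeneous}. A subfunctor is {\em graded} if its values are spanned by homogeneous elements. The inclusion above shows that homogeneous elements generate graded subfunctors. If $A\subset B$ are graded subfunctors, $B/A$ inherits the grading.

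\begin{lm}\label{l-kill}
If $x\in X(E)_W$ and $\theta\in\fa_W^{n+1}(V)$, then $\theta_*x=0$.
\end{lm}

\begin{proof}
By linearity we may take $x=[\alpha]\otimes u$ with $\alpha(U)=W$, and $\theta=[\varphi]\prod_{i=0}^n([\psi_i]-1)$ with $\psi_i|_W=0$. Every linear map in the expansion of $\theta$ agrees with $\varphi$ on $W$. So $\theta_*x=[\varphi\alpha]\otimes\theta_*u$, which is zero by (\ref{e-pol}).
\end{proof}

\begin{lm}\label{l-length}
A graded subfunctor $A$ of $X$ is generated by $A(k^{d+n})$. Consequently, chains of graded subfunctors of $X$ have length at most $\dim X(k^{d+n})$.
\end{lm}

\begin{proof}
Let $x\in A(E)_W$ be nonzero, so that $\dim W\leq d$. Decompose $E$ as the direct sum of $W$ and of lines, with projections $\pi,\epsilon_1,\dots,\epsilon_r$. In $P_E(E)$ we have
$$[\mathrm{id}_E]=[\pi]\prod_{i=1}^r[\epsilon_i]=\sum_{S\subset\{1,\dots,r\}}[\pi]\prod_{i\in S}\big([\epsilon_i]-1\big).$$
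The terms with $|S|>n$ kill $x$ by Lemma \ref{l-kill}. The others are linear combinations of maps of rank $\leq d+n$, and such maps factor through $k^{d+n}$. Hence $x=[\mathrm{id}_E]_*x$ lies in the subfunctor generated by $A(k^{d+n})$.
\end{proof}

\subsection{Proper quotients of a layer}

\begin{pr}\label{p-det}
Let $A\subsetneq B$ be graded subfunctors of $X$ with no graded subfunctor strictly between them. Then every proper quotient of $Y=B/A$ lies in $\C_{d-1}$.
\end{pr}

\begin{proof}
By hypothesis, every nonzero homogeneous element of $Y$ generates $Y$.

Let $M$ be a nonzero subfunctor of $Y$. Choose a nonzero $y\in M(E)$, and write it as a sum of nonzero homogeneous components
$$y=y_0+y_1+\dots+y_m,\qquad y_i\in Y(E)_{W_i},$$
where the $W_i$ are distinct and $W_0$ has the largest dimension. Then $\dim(W_0\cap W_i)\leq d-1$ for $i\geq1$. Since $y_0$ generates $Y$, the morphism
$$P_E\to Y/M,\qquad\theta\mapsto\theta_*y_0 \bmod M$$
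is surjective. Its kernel contains $\fa_{W_0}^{n+1}$ by Lemma \ref{l-kill}. It also contains $\fb=\prod_{i=1}^m\fa_{W_i}^{n+1}$. Indeed, an element $\theta$ of $\fb$ kills $y_1,\dots,y_m$ by the same lemma, so $\theta_*y_0=\theta_*y$ lies in $M$.

By (\ref{e-sum}) we have $\fa_{W_0\cap W_i}^{2n+1}\subset\fa_{W_0}^{n+1}+\fa_{W_i}^{n+1}$. Multiplying these inclusions gives
$$\prod_{i=1}^m\fa_{W_0\cap W_i}^{2n+1}\subset\fa_{W_0}^{n+1}+\fb .$$
So $Y/M$ is a quotient of $P_E/\prod_{i=1}^m\fa_{W_0\cap W_i}^{2n+1}$, which lies in $\C_{d-1}$ by Proposition \ref{p-prod}. (If $m=0$, as is forced when $d=0$, the product is empty and $Y/M=0$.)
\end{proof}

\section{Application to the structure of $I^{\otimes d}\otimes F$}\label{s4}

\subsection{Proof of the main theorem}\label{s-main}

\begin{theo}\label{th-main}
We have $\C_d\subset\N_d$ for all $d$. In particular, $P^{\otimes d}\otimes F$ is noetherian of type $d$ for every $d\geq 0$ and every finite functor $F$.
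\end{theo}

\begin{proof}
The case $d=-1$ is trivial. Let $d\geq0$ and assume $\C_{d-1}\subset\N_{d-1}$. Let $X=P_U\otimes F$ with $\dim U\leq d$ and $F$ finite. By Lemma \ref{l-length}, $X$ has a finite maximal chain of graded subfunctors. By Proposition \ref{p-det}, its layers satisfy $(*_d)$. Hence $X\in\N_d$. As $\N_d$ is thick, it contains $\C_d$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
The functor $I^{\otimes d}\otimes F$ is the dual of $P^{\otimes d}\otimes DF$, and $DF$ is finite. So it is artinian of type $d$ by Theorem \ref{th-main}, and artinian by Lemma \ref{l-type}. Theorem \ref{th1} is the case $k=\FF$, $d=2$, $F=\Lambda^n$.
\end{proof}

\subsection{The type cannot be lowered}

\begin{lm}\label{l-desc}
Let $d\geq0$ and $X\in\N_d$, and let $X_0\supset X_1\supset\cdots$ be subfunctors of $X$. Then $X_j/X_{j+1}\in\N_{d-1}$ for all large $j$.
\end{lm}

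\begin{proof}
Passing to the chains induced on the layers of a finite filtration, we may assume that $X$ satisfies $(*_d)$. Either the chain is eventually zero, or each $X_j/X_{j+1}$ is contained in the proper quotient $X/X_{j+1}$.
\end{proof}

Let $\fm=\fa_0\subset P$ be the augmentation ideal. The functor $\fm^j/\fm^{j+1}$ is finite, being a quotient of $V\mapsto(k\otimes_{\mathbb Z}V)^{\otimes j}$. It is nonzero, because each $\fm(V)$ is nilpotent and $\fm^j(k^j)\neq0$.

\begin{pr}
If $F$ is finite and nonzero, then $P^{\otimes d}\otimes F\notin\N_{d-1}$.
\end{pr}

\begin{proof}
This is clear for $d=0$. For $d\geq1$, the subfunctors $P^{\otimes(d-1)}\otimes\fm^j\otimes F$ form a decreasing chain with layers $P^{\otimes(d-1)}\otimes(\fm^j/\fm^{j+1})\otimes F$. By induction, none of these layers lies in $\N_{d-2}$. Now apply Lemma \ref{l-desc}.
\end{proof}

\subsection{The functors $L^2_n$ and $D^2_n$}

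Let $k=\FF$ and $\bar P=P/k[0]\simeq\fm$. We recall a construction from \cite[\S\S\,5.1--5.2]{Dj-div}. The space $\Lambda^2(\bar P(V))$ is the direct sum, over the planes $W\subset V$, of the three-dimensional $GL(W)$-modules $\Lambda^2(\bar P(W))$. Each of these is the sum of a trivial module $R_1(W)$ and a simple module $R_2(W)$ of dimension $2$. This splits the functor $\Lambda^2(\bar P)$ into two summands.

Let $F$ be the finite functor $\Lambda^n\circ\Lambda^3$, and consider the morphism $\Lambda^2(\bar P)\otimes\Lambda^n\to\Lambda^2(\bar P)\otimes F$ given by
$$([u]\wedge[v])\otimes(a_1\wedge\dots\wedge a_n)\mapsto([u]\wedge[v])\otimes\bigwedge_{s=1}^n(u\wedge v\wedge a_s).$$
Its image splits accordingly as $Y_1\oplus Y_2$. By definition, $D^2_n$ and $L^2_n$ are the duals of $Y_1$ and $Y_2$. If $u,v$ is a basis of $W$, the map $a\mapsto u\wedge v\wedge a$ depends only on $W$ and embeds $V/W$ in $\Lambda^3V$. Hence
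$$Y_i(V)\simeq\bigoplus_{W\subset V,\ \dim W=2}R_i(W)\otimes\Lambda^n(V/W).$$

\begin{pr}
The functors $L^2_n$ and $D^2_n$ are simple artinian of type $2$.
\end{pr}

\begin{proof}
Let $Y=Y_i$. The embedding $\Lambda^2(\bar P)\hookrightarrow\bar P^{\otimes2}$ makes $Y$ a subfunctor of $\bar P^{\otimes2}\otimes F$, and a quotient $B/A$ of graded subfunctors of $P^{\otimes2}\otimes F$.

Take a nonzero element of $R_i(W)\otimes\Lambda^n(V/W)$ and a basis of a complement of $W$. A suitable coordinate projection fixing $W$ sends this element to a nonzero pure tensor $\rho\otimes e_1\wedge\dots\wedge e_n$. As $R_i(W)$ is simple, that tensor generates $Y$. So Proposition \ref{p-det} applies, and by Theorem \ref{th-main} the proper quotients of $Y$ lie in $\N_1$.

It remains to show that $Y\notin\N_1$. For $j\geq1$, put $Y^j=Y\cap(\bar P\otimes\fm^j\otimes F)$. The intersection of the $Y^j$ is zero. None of them is zero, since $\dim Y(k^r)$ is at least a positive constant times $4^r$ for large $r$, whereas $\dim(Y/Y^j)(k^r)$ is at most $2^r$ times a polynomial in $r$. So infinitely many of the $Y^j/Y^{j+1}$ are nonzero. Each embeds in a functor of the form $\bar P\otimes F'$. By Lemma \ref{l-desc}, it suffices to see that $\bar P\otimes F'$ has no nonzero subfunctor of finite length.

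Let $z=\sum_{v\neq0}[v]\otimes u_v\in(\bar P\otimes F')(E)$ with $u_{v_0}\neq0$, and choose $\lambda\in E^*$ with $\lambda(v_0)=1$. For $w\in k^r$, let $\varphi_w:E\to E\oplus k^r$ be the injection $v\mapsto(v,\lambda(v)w)$. The element $[\varphi_{w'}]_*z$ has a nonzero coefficient on $[(v_0,w)]$ exactly when $w'=w$. So these $2^r$ elements are linearly independent. The subfunctor generated by $z$ therefore grows exponentially, and it is not of finite length.
\end{proof}

\end{document}
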